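\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{prob}[theorem]{Problem}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\calC}{\mathcal C}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Growth of lattice animals in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in any Cayley graph of a non-elementary hyperbolic group, the number of connected $n$--element sets containing the identity is asymptotic to $\alpha\, n^{-3/2}\lambda^n$. The same law holds for lattice trees and bond animals, and in every finitely generated acylindrically hyperbolic group. The proof uses ping-pong and a gap between growth rates to describe animals exactly by a branching process.

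We also obtain this law for critical and subcritical percolation clusters, and show that in all of these models a large random animal converges to the continuum random tree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Upsilon$ be a connected, locally finite, simplicial graph with a proper and cocompact action of a group $G$. The reader may keep in mind a Cayley graph of $G$. An \emph{animal} is a finite connected subgraph of $\Upsilon$. Three families of animals are traditionally counted: \emph{site animals} are the induced ones, \emph{lattice trees} are those without cycles, and \emph{bond animals} are arbitrary. The \emph{size} $|A|$ is the number of vertices in the first two families, and the number of edges in the third. Having chosen a family and a vertex $o$, set
\[
a_n = \#\{ A : o \in A, \ |A| = n \}.
\]

This sequence grows exponentially, at a rate $\lambda$ that depends on the details of $\Upsilon$. The basic problem is to find the correction to exponential growth. On a regular tree, an explicit computation \cite{FE61} gives
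\begin{equation}\label{Eqn:Law}
a_n \sim \alpha\, n^{-3/2} \lambda^n
\end{equation}
for a constant $\alpha>0$. This \emph{mean-field} law is predicted for $\ZZ^d$ when $d>8$ \cite{LI79}, and one expects it on nonamenable graphs as well.

Hara and Slade proved \eqref{Eqn:Law} for lattice trees in $\ZZ^d$ with $d$ large \cite{HS92}, and proved mean-field estimates for the generating function of bond animals \cite{HS90}. In negative curvature, the closest earlier work is by Madras and Wu \cite{MW10}, who obtained mean-field critical exponents for trees and animals on regular tessellations of hyperbolic $2$--space and $3$--space. To our knowledge, the exponent was not known for general hyperbolic groups, and \eqref{Eqn:Law} itself was not known for any one-ended hyperbolic group. We settle the problem for these groups, and for a much larger class.

\begin{theorem}\label{Thm:Count}
Let $G$ be an acylindrically hyperbolic group acting properly and cocompactly on a graph $\Upsilon$, and let $o$ be a vertex. For each of the families of site animals, lattice trees, and bond animals, there are constants $\alpha, \lambda>0$ such that
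\[
a_n \sim \alpha\, n^{-3/2} \lambda^n .
\]
\end{theorem}

Acylindrically hyperbolic groups include non-elementary hyperbolic and relatively hyperbolic groups, all but finitely many mapping class groups of finite-type surfaces, and $\mathrm{Out}(F_r)$ for $r \geq 2$; see \cite{Osi16}. Virtually cyclic groups are excluded by definition, and Example~\ref{Ex:Line} shows that they must be. No assumption is made on the degree, girth, or spectral radius of $\Upsilon$.

Theorem~\ref{Thm:Count} has two probabilistic companions. In Bernoulli bond percolation, each edge is retained independently with probability $p$. We write $K_o$ for the cluster of $o$, and $p_c$ for the critical probability.

\begin{theorem}\label{Thm:Percolation}
Let $G$, $\Upsilon$, and $o$ be as above, and let $0<p\leq p_c$. There are constants $\alpha,\lambda>0$ such that
\[
\PP_p( K_o \text{ has exactly $n$ vertices}) \sim \alpha\, n^{-3/2} \lambda^n .
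\]
Here $\lambda<1$ if $p<p_c$, and $\lambda=1$ if $p=p_c$.
\end{theorem}

At $p_c$, the probability that $K_o$ has \emph{at least} $n$ vertices was known to lie between two multiples of $n^{-1/2}$. This is due to Hutchcroft for hyperbolic graphs \cite{Hut19} and to Choi and Seo for acylindrically hyperbolic groups \cite{CS25}. It extends to all nonamenable quasi-transitive graphs by the operator bound in the recent preprint \cite{OAI26}. In our setting, Theorem~\ref{Thm:Percolation} sharpens this tail estimate to an asymptotic formula for the individual probabilities.

\begin{theorem}\label{Thm:Shape}
Let $A_n$ be a uniformly random animal counted by $a_n$ in Theorem~\ref{Thm:Count}, or the cluster of Theorem~\ref{Thm:Percolation} conditioned to have $n$ vertices. Let $\dist_{A_n}$ be its path metric. There are constants $c,c'>0$ with the following properties.
\begin{enumerate}
\item The space $(A_n,\, c\, n^{-1/2} \dist_{A_n})$ converges in law to Aldous' continuum random tree, in the Gromov--Hausdorff topology.
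\item For every $\eta>0$, with probability tending to $1$, all vertices $u,v \in A_n$ satisfy $\dist_\Upsilon(u,v) \geq c' \dist_{A_n}(u,v) - \eta \sqrt n$.
\end{enumerate}
\end{theorem}

In particular, the diameter of $A_n$ in $\Upsilon$ has order $\sqrt n$. Our methods do not reach arbitrary nonamenable graphs; see Problem~\ref{Prob:Nonamenable}.

\subsection{Geometric tools}
Our starting point is the proof by Dahmani, Futer, and Wise \cite{DFW19} that a non-elementary hyperbolic group grows faster than any quasiconvex subgroup $H$ of infinite index. They use ping-pong to find a long element $g$ that joins elements of $H$ freely. The resulting words are too numerous for $H$ to have the full growth rate. (For recent growth gaps in acylindrically hyperbolic groups, see Ding and Yang \cite{DY26}.)

We apply this idea to finite subgraphs in place of group elements. The role of $g$ is played by a long path, called a \emph{strut}. In Section~\ref{Sec:PingPong}, ping-pong shows that animals can be glued freely along suitably placed struts, called \emph{cuts}, and that every animal has a canonical decomposition along its cuts. This is a branching analogue of Kesten's decomposition of self-avoiding bridges into irreducible ones \cite{Kes63}.

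Section~\ref{Sec:Gap} proves the corresponding growth gap: animals with few cuts grow exponentially more slowly than all animals. The count follows the pattern theorems of Kesten \cite{Kes63} and Madras \cite{Mad99}. The geometric input is that struts can be attached at a definite fraction of the vertices of any animal. Statements of this type go back to \cite{BS01, MW10, BE12}, and appear as supporting hyperplane theorems in \cite{Hut19, CS25}. We need many struts to be attached at once, so we give a complete proof.

\subsection{Probabilistic tools}
The decomposition turns a random animal into a Galton--Watson tree whose vertices are labeled by smaller animals. We cannot compute the offspring distribution. Instead, Section~\ref{Sec:Count} uses a classical lower bound on the generating function of animals to show that this distribution is critical and has finite variance. Theorems~\ref{Thm:Count} and~\ref{Thm:Percolation} then follow from the local limit theorem. The classical material is collected in Sections~\ref{Sec:Animals} and~\ref{Sec:Branching}.

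Theorem~\ref{Thm:Shape} is proved in Section~\ref{Sec:Shape}, by comparing an animal with its Galton--Watson tree. Similar comparisons are used for other tree-like random graphs in \cite{PSW16, KR20}. Section~\ref{Sec:Examples} contains examples and questions.

\section{Lattice Animal Background}\label{Sec:Animals}

From now on, $G$ and $\Upsilon$ are as in Theorem~\ref{Thm:Count}. We write $\dist = \dist_\Upsilon$, and $V(A)$ for the vertex set of $A$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Weights}
We treat four models together. Each has a family of \emph{admissible} animals, a size $|A|$, and a $G$--invariant weight $w(A)>0$. In the three models of Theorem~\ref{Thm:Count}, all weights are $1$. In percolation with $0<p \leq p_c$, every animal is admissible, $|A|$ is the number of vertices, and $w(A)$ is the probability that $A$ is a cluster. If $A$ has $e$ edges and $V(A)$ spans $e'$ edges of $\Upsilon$, this probability is
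\[
w(A) = p^{e} (1-p)^{\sum_{v \in V(A)} \deg_\Upsilon(v) - e' - e}.
\]
(Note that $p_c<1$, since $\Upsilon$ is nonamenable.) The next lemma is immediate from these definitions.

\begin{lemma}\label{Lem:Weights}
The following hold in each of the four models.
\begin{enumerate}
\item\label{Itm:Local} If $A \subset A'$ are admissible and differ by $j$ vertices and edges, then $w(A') \geq C^{-j} w(A)$.
\item\label{Itm:Product} Let $A = A_1 \cup A_2$, where $A_1, A_2$ are animals whose intersection is an induced path $s$ of $\Upsilon$. Suppose that no edge of $\Upsilon$ joins $V(A_1) \setminus V(s)$ to $V(A_2) \setminus V(s)$. Then $A$ is admissible if and only if $A_1$ and $A_2$ are, in which case
\[
|A| + |s| = |A_1| + |A_2| \qquad \text{and} \qquad w(A)\, w(s) = w(A_1)\, w(A_2).
\]
\end{enumerate}
\end{lemma}

All sums over animals range over admissible ones. Let $a_n(o)$ be the total weight of the animals of size $n$ containing $o$. Choose a set $V_0$ of representatives for the orbits of vertices, and define
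\[
\bar a_n = \sum_{o \in V_0} a_n(o), \qquad
\lambda = \limsup_{n \to \infty} \sqrt[n]{\bar a_n}, \qquad
z_c = 1/\lambda, \qquad
g(z) = \sum_n \bar a_n z^n .
\]
Since $\Upsilon$ has bounded degree and geodesic segments are admissible, $0<\lambda<\infty$.

\subsection{The mean-field bound}
We use the following facts about percolation. The first is due to Aizenman and Newman \cite{AN84} together with Aizenman and Barsky \cite{AB87}, and the inequality in the second is from \cite{AB87}. See \cite{AV08} for the quasi-transitive setting. Finiteness of critical clusters holds on all quasi-transitive graphs of exponential growth \cite{Hut16}.

\begin{theorem}\label{Thm:PercFacts}
If $p<p_c$, then $\PP_p(|K_o| \geq n)$ decays exponentially in $n$. If $p=p_c$, then $K_o$ is almost surely finite, and $1 - \EE_{p}[z^{|K_o|}] \geq c \sqrt{1-z}$ for all $z<1$ close to $1$.
\end{theorem}

Thus $z_c>1$ when $p<p_c$, and $z_c=1$ when $p=p_c$. The next statement is a standard consequence of the tree-graph inequality \cite{AN84, BFG86, TH87}. We include a proof that covers all of our models.

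\begin{proposition}[Mean-field bound]\label{Prop:MeanField}
If $g(z_c)<\infty$, then $g(z_c) - g(z) \geq c\sqrt{z_c-z}$ for all $z<z_c$ close to $z_c$.
\end{proposition}

\begin{proof}
For critical percolation, this is Theorem~\ref{Thm:PercFacts}. In the other cases, let
\[
\chi(z) = \sum_{o \in V_0} \sum_{A \ni o} \#V(A)\, w(A)\, z^{|A|}.
\]
We will find polynomials $\chi_N$ that increase to $\chi$ and satisfy
\begin{equation}\label{Eqn:DiffIneq}
\chi_N' \leq C \chi_N^3
\end{equation}
on a neighborhood of $z_c$, where neither $C$ nor the neighborhood depends on $N$. We use the following observation. A finite tree with three marked vertices is a union of three subtrees that pairwise intersect in a single common vertex $v$, with the $i$-th subtree containing the $i$-th mark. (Take $v$ to be the median of the marks.)

In the three counting models, define $\chi_N$ by imposing $|A| \leq N$. Then $\chi_N'(z)$ is at most a constant times the sum of $z^{|A|}$ over animals with three marked vertices, the first lying in $V_0$. Split a spanning tree of $A$ as above. For site animals, replace each subtree by the subgraph it induces. For bond animals, add each remaining edge of $A$ to one subtree that it touches. We obtain admissible animals $A_1,A_2,A_3$ of size at most $N$, which determine $A$, and whose sizes add up to $|A|$ or $|A|+2$. Summing over $v$, the marks, and the $A_i$ gives \eqref{Eqn:DiffIneq}.

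For subcritical percolation, we may restrict to $z \geq 1$ and set
\[
\chi_N(z) = \sum_{o \in V_0} \sum_{j \leq N} (z-1)^j \, \EE_p\Big[ |K_o| \tbinom{|K_o|}{j} \Big].
\]
Since $(j+1)\binom{k}{j+1} \leq k \binom kj$, the derivative $\chi_N'(z)$ is at most
\[
\sum_{o \in V_0} \ \sum_{x,y} \ \sum_{\#S \leq N} (z-1)^{\#S} \, \PP_p\big( \{x,y\} \cup S \subset K_o \big),
\]
where $x,y$ are vertices and $S$ is a set of vertices. On this event, split a spanning tree of $K_o$ with marks $o,x,y$, and partition $S$ among the subtrees. The subtrees are edge-disjoint, so the BK inequality \cite{BK85} bounds the sum by $\chi_N^3$.

Now integrate \eqref{Eqn:DiffIneq} over $[z,z']$, where $z<z_c<z'$. This gives $\chi_N(z)^{-2} - \chi_N(z')^{-2} \leq C(z'-z)$. Letting $N \to \infty$ and then $z' \to z_c$, we get $\chi(z) \geq c(z_c-z)^{-1/2}$. Since $\chi \leq z g' + g$, another integration finishes the proof.
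\end{proof}

\section{Branching Process Background}\label{Sec:Branching}

Let $B$ be a random element of a countable set of labels, and let $\xi = \xi(B)$ and $\zeta = \zeta(B)$ be non-negative integers determined by $B$. We form a labeled Galton--Watson tree $\TT$: each vertex $u$ receives an independent copy $B_u$ of $B$, and has $\xi(B_u)$ ordered children. The \emph{total size} is $Z = \sum_u \zeta(B_u)$.

We need the local limit theorem in the following form \cite[Theorem 22.1]{BR76}.

\begin{theorem}[Local limit]\label{Thm:LLT}
Let $S_k$ be a sum of $k$ independent copies of a random vector in $\ZZ^2$, with mean $\mu$ and finite variance, whose support contains $0$ and generates $\ZZ^2$. Let $\psi$ be the centered Gaussian density with the same covariance as this vector. Writing $y = (x-k\mu)/\sqrt k$, we have
\[
\lim_{k \to \infty} \ \sup_{x \in \ZZ^2} \ (1+\|y\|^2)\, \big| k\, \PP(S_k=x) - \psi(y) \big| = 0.
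\]
\end{theorem}

\begin{proposition}\label{Prop:TotalSize}
Suppose that $\EE \xi = 1$ and that $(\xi,\zeta)$ satisfies the hypotheses of Theorem~\ref{Thm:LLT}. Let $b = \EE\zeta$ and $\sigma^2 = \operatorname{Var} \xi$. Then
\begin{enumerate}
\item\label{Itm:Size} $\PP(Z=n) \sim \sqrt{b/2\pi\sigma^2}\; n^{-3/2}$.
\item\label{Itm:LLN} If $\EE|f(B)|<\infty$, then conditionally on $Z=n$, the average $\frac 1n \sum_u f(B_u)$ converges in probability to $\EE f(B)/b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_1, B_2, \ldots$ be independent labels, and $S_k = \sum_{i \leq k} (\xi(B_i),\zeta(B_i))$. By the cycle lemma (compare \cite{Dwa69}),
\begin{equation}\label{Eqn:Cycle}
\PP(\#\TT = k,\ Z=n) = \tfrac 1k\, \PP\big(S_k = (k-1,n)\big).
\end{equation}
This remains true if a condition on the multiset of labels is imposed on both sides.

By Theorem~\ref{Thm:LLT}, and Chebyshev's inequality for small $k$, the quantity \eqref{Eqn:Cycle} is at most $C k^{-1}(k + (n-kb)^2)^{-1}$. Fix $M$. The terms with $k<n/2b$ add up to $O(n^{-2}\log n)$. The other terms with $|n-kb|>M\sqrt n$ add up to at most $C n^{-3/2}/M$. The terms with $|n-kb| \leq M \sqrt n$ form a Riemann sum:
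\[
\sum_k \frac{1}{k^2} \Big( \psi\Big(0, \frac{n-kb}{\sqrt k}\Big) + o(1) \Big) \ \sim \ \sqrt b\; n^{-3/2} \int_{-M\sqrt b}^{M \sqrt b} \psi(0,t)\, dt .
\]
As $M \to \infty$, the integral tends to $(2\pi\sigma^2)^{-1/2}$. This proves \eqref{Itm:Size}.

For \eqref{Itm:LLN}, suppose that $\sum_{i \leq k} f(B_i)$ deviates from its mean by $\eta k$. Then the sum over one half of the indices deviates by $\eta k/2$, an event of probability $o(1)$. Given the labels in that half, the event $S_k=(k-1,n)$ has probability $O(1/k)$. Thus such deviations contribute $o(k^{-2})$ to \eqref{Eqn:Cycle}, and $o(n^{-3/2})$ to the sum over $|n-kb| \leq M\sqrt n$. Since $M$ is arbitrary, the result follows.
\end{proof}

For a vertex $u$ of an ordered rooted tree, let $|u|$ be its height. Let $W(u)$ be the number of children of proper ancestors of $u$ that lie to the right of the path from the root to $u$. In depth-first order, $W$ is the {\L}ukasiewicz walk of the tree. Broutin and Marckert proved that this walk and the height process converge to multiples of the same Brownian excursion \cite[Theorems 1 and 3]{BM14}. We use their result as follows.

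\begin{theorem}\label{Thm:BM}
Let $\TT_k$ be uniform among the ordered rooted trees with $k$ vertices and a prescribed empirical offspring distribution. Suppose that these distributions converge, along with their second moments, to a law of variance $\sigma^2 \in (0,\infty)$, and that the largest degree is $o(\sqrt k)$. Then $\TT_k$, rescaled by a constant times $k^{-1/2}$, converges in law to the continuum random tree of \cite{Ald93}. Moreover, $k^{-1/2} \max_u \big| W(u) - \frac{\sigma^2}{2} |u| \big| \to 0$ in probability.
\end{theorem}

\section{Ping-pong for animals}\label{Sec:PingPong}

The goal of this section is Theorem~\ref{Thm:Amalgam}, which replaces the free product $H * \langle g \rangle$ of \cite{DFW19}.

\subsection{Arms and struts}
An isometric action of $G$ on $(X,d)$ is \emph{acylindrical} if for every $r$ there are $\ell, N$ such that, whenever $d(x,y) \geq \ell$, at most $N$ elements of $G$ move both $x$ and $y$ by at most $r$. By Osin \cite[Theorems 1.1 and 1.2]{Osi16}, our group has a possibly infinite generating set $\Sigma$ whose Cayley graph is hyperbolic, such that the action on this graph is acylindrical and has two independent loxodromic elements.

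Fix a vertex $o$, and form a graph $X$ by adding to $\Upsilon$ the edges from $go$ to $gso$, for $g \in G$ and $s \in \Sigma$. The orbit map is an equivariant quasi-isometry from Osin's Cayley graph to $X$, so the action on $X$ has the same properties. Let $d \leq \dist$ be the metric of $X$, and write $(u|v)_x = \frac12( d(x,u)+d(x,v)-d(u,v))$. Fix $\delta \geq 1$ such that all vertices satisfy
\begin{equation}\label{Eqn:Hyp}
(u|v)_x \geq \min\{ (u|y)_x, (y|v)_x \} - \delta .
\end{equation}
We will repeatedly use the identities
\begin{equation}\label{Eqn:Identities}
\begin{gathered}
(u|y)_x + (u|x)_y = d(x,y), \\
(u|v)_y = d(x,y) + (u|v)_x - (u|y)_x - (v|y)_x .
\end{gathered}
\end{equation}
All paths below lie in $\Upsilon$, while all Gromov products are measured in $X$.

\begin{lemma}\label{Lem:Arms}
There are a bi-infinite induced path $\beta \subset \Upsilon$ and a constant $C_0 \geq 1$ with the following property. Let $\varrho$ be a segment of $\beta$, with either direction. Then every vertex $x$ is the start of three paths, called \emph{arms}, such that:
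\begin{enumerate}
\item Each arm is a path of length at most $C_0$, followed by a translate of $\varrho$.
\item\label{Itm:Quasi} For each arm $\gamma$ and $i \leq j \leq k$, we have $d(\gamma_i,\gamma_j) \geq (j-i)/C_0 - C_0$ and $(\gamma_i|\gamma_k)_{\gamma_j} \leq C_0$.
\item\label{Itm:Diverge} The endpoints $y,y'$ of two different arms at $x$ satisfy $(y|y')_x \leq C_0$.
\item\label{Itm:Orbits} As $x$ varies, the arms fall into at most $C_0$ orbits under $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t \in G$ be loxodromic on $X$. Let $Y$ be the subgraph of $\Upsilon$ induced by the $\langle t \rangle$--translates of a path from $o$ to $to$. Then $Y$ is infinite, connected, and $\langle t \rangle$--cocompact, so it contains a bi-infinite path $\beta$ that is geodesic in $Y$. Such a path is induced. It is a quasigeodesic in $X$, because $Y \to X$ is a quasi-isometric embedding.

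Using powers of a loxodromic independent of $t$, choose $g_1,g_2,g_3$ that send the pair of fixed points of $t$ in $\partial X$ to three disjoint pairs. Then $(y|y')_o$ is bounded for $y \in g_iY$ and $y' \in g_jY$ with $i \neq j$.

Translate $\varrho$ by a power of $t$, so that it starts a bounded distance from $o$. For $x \in V_0$, let the $i$-th arm be a geodesic of $\Upsilon$ from $x$ to the start of $g_i\varrho$, followed by $g_i\varrho$. For other $x$, translate the arms of a vertex of $V_0$. All arms are quasigeodesics in $X$, with constants independent of $\varrho$. Thus \eqref{Itm:Quasi} follows from the Morse lemma, and the other properties hold by construction.
\end{proof}

Set $E = 4(C_0+\delta)$ and $\kappa = 2E$.

\begin{construction}[The model strut]\label{Const:Strut}
Since $\Upsilon$ is not a line, every vertex is a bounded distance from a vertex of degree at least $3$. A shortest path from a vertex of $\beta$ to such a vertex cannot leave $\beta$. As $\beta$ is induced, it follows that every long segment of $\beta$ has a neighbor outside $\beta$.

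Choose two such neighbors $x_0'$ and $y_0'$, with $y_0'$ much farther along $\beta$. Let $x_0$ be the last vertex of $\beta$ adjacent to $x_0'$, and $y_0$ the first vertex of $\beta$ adjacent to $y_0'$. We may assume that
\[
L = d(x_0,y_0) \geq 10\kappa .
\]
Let $m$ be the segment of $\beta$ directed from $x_0$ to $y_0$. For a translate $s$ of $m$ whose endpoints are $x$ and $y$, in either order, define
\[
\Omega(s,x) = \{x\} \cup \big\{ v : (v|y)_x \leq \kappa \ \text{ and } \ \dist(v, V(s) \setminus \{x\}) \geq 2 \big\}.
\]
\end{construction}

One should think of $\Omega(s,x)$ as the region behind the end $x$ of $s$.

\begin{lemma}[Ping-pong]\label{Lem:PingPong}
Let $s_1,\ldots,s_k$ be translates of $m$, where $s_i$ has endpoints $x_i$ and $y_i$ in either order. Suppose that $y_{i-1} \in \Omega(s_i,x_i)$ and $y_i \in \Omega(s_{i-1},y_{i-1})$ for $1<i \leq k$. Then $d(u,v) \geq 2k$ for all $u \in \Omega(s_1,x_1)$ and $v \in \Omega(s_k,y_k)$.
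\end{lemma}

\begin{proof}
Fix $v$. We show by downward induction that $(v|x_i)_{y_i} \leq \kappa+\delta$. This holds for $i=k$. Assume it for $i$, and let $u \in \Omega(s_i,x_i)$. Then $d(u,y_i) \geq (u|x_i)_{y_i} \geq L-\kappa$, so \eqref{Eqn:Hyp} forces $(u|v)_{y_i} \leq \kappa+2\delta$. Consequently,
\begin{equation}\label{Eqn:Step}
d(u,v) \geq d(y_i,v)+2 \qquad \text{and} \qquad (v|y_i)_u \geq L-2\kappa-2\delta > \kappa+\delta .
\end{equation}
If $i>1$, take $u=y_{i-1}$. Since $(y_i|x_{i-1})_{u} \leq \kappa$, the second inequality and \eqref{Eqn:Hyp} give $(v|x_{i-1})_{u} \leq \kappa+\delta$. This completes the induction. Applying the first inequality of \eqref{Eqn:Step} $k$ times proves the lemma.
\end{proof}

\subsection{Cuts}
A \emph{strut} of an animal $A$ is a translate of $m$ contained in $A$, whose interior vertices have degree $2$ in $A$ and whose endpoints do not. A strut is determined by any one of its edges. Hence distinct struts can meet only at common endpoints.

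Let $\calC$ be a set of struts of $A$. Deleting their edges and interior vertices breaks $A$ into components, called \emph{pieces}. We call $\calC$ a \emph{cut system} if the following holds for every $s \in \calC$ and each endpoint $x$ of $s$:
\begin{equation}\label{Eqn:CutSystem}
\parbox{0.8\textwidth}{The piece containing $x$, and every strut of $\calC \setminus \{s\}$ that touches this piece, have all their vertices in $\Omega(s,x)$.}
\end{equation}
Consider the graph whose vertices are the pieces and whose edges are the members of a cut system. Lemma~\ref{Lem:PingPong} applies to every non-backtracking path in this graph. It follows that the graph is a tree, and that pieces at distance $k$ in this tree are at distance at least $2k$ in $\Upsilon$.

Condition \eqref{Eqn:CutSystem} concerns only the adjacent piece. This is what makes the decomposition canonical.

\begin{lemma}\label{Lem:Union}
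The union of two cut systems of $A$ is a cut system.
\end{lemma}

\begin{proof}
Let $\calC, \calC'$ be cut systems, and let $x$ be an endpoint of $s \in \calC$. The piece $P$ of $\calC \cup \calC'$ containing $x$ lies in a piece $P_0$ of $\calC$. Any other member of $\calC \cup \calC'$ touching $P$ either belongs to $\calC$ and touches $P_0$, or is contained in $P_0$. Thus \eqref{Eqn:CutSystem} is inherited from $\calC$. The case $s \in \calC'$ is symmetric.
\end{proof}

Therefore $A$ has a largest cut system. Its members are the \emph{cuts} of $A$. A \emph{leaf} of an animal is a vertex of degree $1$.

\begin{theorem}[Free amalgam]\label{Thm:Amalgam}
Let $s$ be a translate of $m$ with endpoints $x,y$. Consider pairs of animals $(A_1,A_2)$, both having $s$ as a cut, such that $y$ is a leaf of $A_1$ and $x$ is a leaf of $A_2$.
\begin{enumerate}
\item\label{Itm:Separate} Every such pair satisfies the hypotheses of Lemma~\ref{Lem:Weights}\eqref{Itm:Product}.
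\item\label{Itm:Cuts} The cuts of $A_1 \cup A_2$ are the cuts of $A_1$ together with the cuts of $A_2$.
\item\label{Itm:Bijection} Every animal having $s$ as a cut is the union of exactly one such pair.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u \in V(A_1) \setminus V(s)$. Then $u$ lies either in a piece $P$ of $A_1$, or in the interior of a cut other than $s$. In the latter case, let $P$ be the piece at the end of this cut nearer to $s$. Let $s_1, \ldots, s_j = s$ be the path from $P$ to $\{y\}$ in the tree of pieces, and let $x_1$ be the endpoint of $s_1$ in $P$. By \eqref{Eqn:CutSystem}, $u \in \Omega(s_1,x_1)$. In the same way, a vertex $v \in V(A_2) \setminus V(s)$ lies in $\Omega(s_k,y_k)$ for a path $s = s_j, \ldots, s_k$ leading away from $x$ in $A_2$. Lemma~\ref{Lem:PingPong} applies to $s_1,\ldots,s_k$, so $\dist(u,v) \geq 2$. This proves \eqref{Itm:Separate}.

Now suppose that $A = A_1 \cup A_2$ and $A_1 \cap A_2 = s$, where $s$ is a strut of both, $y$ is a leaf of $A_1$, and $x$ is a leaf of $A_2$. Each vertex of $A_1$ other than $y$ has the same degree in $A_1$ as in $A$, and similarly for $A_2$. So the struts of $A$ are those of $A_1$ and those of $A_2$. Condition \eqref{Eqn:CutSystem} is automatic at a leaf. Hence a set of struts containing $s$ is a cut system of $A$ if and only if it restricts to cut systems of $A_1$ and $A_2$. This gives \eqref{Itm:Cuts}.

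Finally, a cut $s$ separates its animal, because the pieces form a tree. The only candidates for $A_1$ and $A_2$ are the two sides, each taken together with $s$. By the previous paragraph, $s$ is a cut of both. This proves \eqref{Itm:Bijection}.
\end{proof}

\section{A growth gap for animals}\label{Sec:Gap}

Regard $m$ as a directed path. Let $N^+(A)$ be the number of directed translates of $m$ that are cuts of $A$ and end at a leaf. Let $N^-(A)$ be the number that are cuts and start at a leaf. This section proves that both numbers are typically linear in $|A|$.

\begin{theorem}[Growth gap]\label{Thm:Gap}
There are $\epsilon>0$ and $\lambda_1<\lambda$ such that for every vertex $o$, the animals $A \ni o$ with $|A|=n$ and $\min\{N^+(A),N^-(A)\} \leq \epsilon n$ have total weight $O(\lambda_1^n)$.
\end{theorem}

We call a cut $s$ counted by $N^\pm(A)$ a \emph{tip of sign $\pm$} if $\{s\}$ is a cut system by itself. This means that $V(A) \setminus V(s) \subset \Omega(s,x)$, where $x$ is the end of $s$ opposite the leaf.

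\subsection{Attaching many tips}

\begin{proposition}\label{Prop:Tips}
There are $c,R>0$ with the following property. For either sign and every admissible animal $A$ with $n$ vertices, there is a set $\calS$ of at least $cn$ translates of $m$, such that every subset $J \subset \calS$ consists of tips of that sign in some admissible animal $A_J \supset A$. Moreover, $A_J$ agrees with $A$ outside the $R$--neighborhood in $\Upsilon$ of the members of $J$.
\end{proposition}

\begin{proof}
We treat the sign $+$. The other sign is obtained by reversing $\beta$. Apply Lemma~\ref{Lem:Arms} to a segment $\varrho$ of $\beta$ that ends with $m$. The length of $\varrho$ will be chosen large, and no constant other than $R$ will depend on it.

\smallskip
\emph{Step 1: Outgoing arms.}
Write $h(v) = d(o,v)$. By Lemma~\ref{Lem:Arms}\eqref{Itm:Diverge} and \eqref{Eqn:Hyp}, at least two of the arms at a vertex $x$ have an endpoint $y$ with $(o|y)_x \leq C_0+\delta$. Keep two such arms at each vertex of $A$, and discard all others. An arm $\gamma$ from $x$ to $y$ has \emph{level} $h(x)$, and defines a $1$--Lipschitz function
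\[
\phi_\gamma(v) = (v|y)_o - h(x) = (v|y)_x - (o|v)_x - (o|y)_x .
\]
Let $v$ lie on $\gamma$, and set $r = d(x,v)$. Then $(v|y)_x \geq r-C_0$. By \eqref{Eqn:Hyp}, one of $(o|v)_x$ and $(v|y)_x$ is at most $C_0+2\delta$. Since $(o|v)_x \leq r$, both cases give $(o|v)_x \leq 2C_0+2\delta$. Therefore,
\begin{equation}\label{Eqn:Depth}
r - E \ \leq \ \phi_\gamma(v) \ \leq \ h(v)-h(x) \ \leq \ r .
\end{equation}

Let $\ell$ and $N$ be acylindricity constants for the displacement $6E$, where $\ell \geq 10E$ is an integer. We take $\varrho$ long enough that all arms reach $d$--distance $\ell$ from their start. Say that distinct arms $\gamma,\gamma'$, ending at $y,y'$, \emph{conflict} if they have the same level and $\phi_\gamma(y') \geq \ell$. This relation is symmetric. The two arms at one vertex do not conflict, by Lemma~\ref{Lem:Arms}\eqref{Itm:Diverge}.

Suppose that $\gamma$ and $\gamma'$ conflict. For $r \in \{0,\ell\}$, let $v$ and $v'$ be their first vertices at $d$--distance $r$ from the start. By \eqref{Eqn:Hyp} and \eqref{Eqn:Depth}, $(v|v')_o \geq h(x)+r-E-2\delta$, and so $d(v,v') \leq 3E$. Hence, if $\gamma'$ and $g\gamma'$ both conflict with $\gamma$, then $g$ moves two vertices at distance $\ell$ by at most $6E$. By Lemma~\ref{Lem:Arms}\eqref{Itm:Orbits}, each arm conflicts with at most $C_0N$ others.

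We may thus choose $U \subset V(A)$ such that no two arms starting in $U$ conflict, the values of $h$ on $U$ are congruent modulo $3\ell$, and
\[
\#U \geq c_0 n, \qquad \text{where} \quad c_0 = \frac{1}{3\ell(2C_0N+1)} .
\]
From now on, we consider only the $2\#U$ arms that start in $U$.

\smallskip
\emph{Step 2: Disjoint shadows.}
Say that $\gamma$ \emph{covers} $u \in U$ if $\phi_\gamma(u) \geq \ell+\delta$. In that case, $h(u)$ exceeds the level of $\gamma$, and hence does so by at least $3\ell$. Two arms of the same level cannot both cover $u$, as they would conflict. If $u$ is covered, its \emph{parent} is the covering arm of highest level. An arm that is not a parent is \emph{free}. There are at least $\#U$ free arms.

\begin{claim}\label{Claim:Disjoint}
The sets $D_\gamma = \{v : \phi_\gamma(v) \geq 3\ell\}$, for free arms $\gamma$, are pairwise disjoint.
\end{claim}

\begin{proof}
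Let $\gamma \neq \gamma'$ be free arms, from $x$ to $y$ and from $x'$ to $y'$, with $h(x) \leq h(x')$. If $D_\gamma$ meets $D_{\gamma'}$, then $(y|y')_o \geq h(x)+2\ell$. Since the arms do not conflict, $h(x')>h(x)$.

Choose $u \in U$ minimizing $h(u)$, subject to
\[
h(u)>h(x) \qquad \text{and} \qquad (u|y')_o \geq h(u)-2E .
\]
By \eqref{Eqn:Depth}, the vertex $x'$ meets these conditions, so $u$ exists. Since $h(u) \geq h(x)+3\ell$, inequality \eqref{Eqn:Hyp} gives $(u|y)_o \geq h(x)+2\ell-\delta$. So $\gamma$ covers $u$. As $\gamma$ is free, the parent of $u$ is an arm from some $x''$ to some $y''$, with $h(x)<h(x'')<h(u)$. But then
\[
(x''|y')_o \geq \min\{ (x''|y'')_o,\ (y''|u)_o,\ (u|y')_o \} - 2\delta \geq h(x'')-2E,
\]
contradicting the choice of $u$.
\end{proof}

\emph{Step 3: Shadows that are nearly empty.}
By Lemma~\ref{Lem:Arms}\eqref{Itm:Quasi} and \eqref{Eqn:Depth}, there is an integer $Q \geq C_0$ such that every arm $\gamma$ stays in $D_\gamma$ after its first $Q$ steps. Let $A^*$ be the union of $A$ with the first $Q$ steps of all the free arms. This is a connected graph with at most $(2Q+1)n$ vertices. Set $K = 2(2Q+1)/c_0$, and call a free arm \emph{good} if $D_\gamma$ contains at most $K$ vertices of $A^*$. By Claim~\ref{Claim:Disjoint}, at least $c_0n/2$ arms are good.

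Let $\gamma$ be good. The function $\phi_\gamma$ is non-positive at the start of $\gamma$, and changes by at most $1$ along each edge. As $A^*$ is connected,
\begin{equation}\label{Eqn:Shallow}
\phi_\gamma(v) \leq 3\ell+K
\end{equation}
for every vertex $v$ of $A^*$.

The arm $\gamma$ ends with a translate $s_\gamma = gm$, running from $x^* = gx_0$ to $y$. Choose $\varrho$ so long that $\phi_\gamma \geq 3\ell+K+3$ on $s_\gamma$. Let $\hat\gamma$ be $\gamma$ together with the edge from $gx_0$ to $gx_0'$. Every vertex of $\hat\gamma$ lies in $A^*$ or in $D_\gamma$. Thus, by Claim~\ref{Claim:Disjoint}, inequality \eqref{Eqn:Shallow} also holds on $\hat\gamma'$ for every other good arm $\gamma'$.

Every vertex $v$ satisfying \eqref{Eqn:Shallow} lies in $\Omega(s_\gamma,x^*)$. Indeed, $\dist(v,s_\gamma) \geq 2$, and $(v|x^*)_o \geq (v|y)_o-\delta$ by \eqref{Eqn:Hyp}. So \eqref{Eqn:Identities} and \eqref{Eqn:Depth} give
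\[
(v|y)_{x^*} = \big( h(x^*) - (x^*|y)_o \big) + \big( (v|y)_o - (v|x^*)_o \big) \leq E+\delta \leq \kappa .
\]
The remaining vertices of $\hat\gamma$ outside $s_\gamma$ also lie in $\Omega(s_\gamma,x^*)$. For those on $g\beta$, this holds by Lemma~\ref{Lem:Arms}\eqref{Itm:Quasi} and because $\beta$ is induced. For $gx_0'$, it holds by the choice of $x_0$.

\smallskip
\emph{Step 4: The animal $A_J$.}
Let $\calS = \{s_\gamma : \gamma \text{ is good}\}$. Given $J \subset \calS$, take the union of $A$ with all $\hat\gamma$ such that $s_\gamma \in J$. For bond animals and percolation, this union is $A_J$. For site animals, pass to the induced subgraph. For lattice trees, pass to a spanning tree that contains $A$, each $s_\gamma \in J$, and the two other edges of $\hat\gamma$ at $x^*$. This is possible because these subgraphs form a forest.

In every case, each vertex of $A_J$ outside $s_\gamma$ lies in $\Omega(s_\gamma,x^*)$. So $y$ is a leaf and the interior vertices of $s_\gamma$ have degree $2$, while $x^*$ has degree at least $3$. Hence $s_\gamma$ is a tip. The arms have bounded length, which gives $R$.
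\end{proof}

\subsection{Comparing growth rates}

\begin{proof}[Proof of Theorem~\ref{Thm:Gap}]
Fix a sign and a vertex $o \in V_0$. Let $b_n$ be the total weight of the animals $A \ni o$ with $|A|=n$ and $N^\pm(A) \leq \epsilon n$. Such an animal has at most $\epsilon n$ tips of the given sign. The number of its vertices is at least a constant times $n$, so Proposition~\ref{Prop:Tips} provides a set $\calS$ with $\#\calS \geq cn$. In this proof, no constant depends on $\epsilon$, and we take $\epsilon<c$.

Let $j = \lfloor \epsilon n \rfloor$. There are at least $(c/\epsilon)^j$ subsets $J \subset \calS$ with $j$ elements. For each one, $n \leq |A_J| \leq n+Cj$, and $w(A_J) \geq C^{-j}w(A)$ by Lemma~\ref{Lem:Weights}\eqref{Itm:Local}.

A tip of $A_J$ at distance more than $R+1$ from the members of $J$ is also a tip of $A$. Hence $A_J$ has at most $\epsilon n + Cj$ tips of the given sign. Given $A_J$, there are thus at most $2^{\epsilon n+Cj}$ choices for $J$, and then at most $C^j$ choices for $A$. We conclude that
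\[
(c/\epsilon)^j\, b_n \ \leq \ C^{j+1} \sum_{k=n}^{n+Cj} \bar a_k .
\]
Taking $n$-th roots gives $\limsup \sqrt[n]{b_n} \leq (C\epsilon)^\epsilon \lambda$. This is less than $\lambda$ for small $\epsilon$.
\end{proof}

\section{Counting animals}\label{Sec:Count}

We now convert Theorem~\ref{Thm:Amalgam} into a branching process, and use Theorem~\ref{Thm:Gap} and Proposition~\ref{Prop:MeanField} to control its moments.

\subsection{A branching process for animals}
An admissible animal is \emph{planted} if it has $m$ as a cut and $x_0$ as a leaf. Let $\calP$ be the set of planted animals, and let $t_n$ be the total weight of those of size $n$.

Write $V_o(A)$ for the number of vertices of $A$ in the orbit $Go$. Let $G_o$ and $G_m$ be the stabilizers of $o$ and of the directed path $m$. For every $G$--invariant function $f \geq 0$,
\begin{equation}\label{Eqn:Reroot}
\sum_{A \ni o,\ N^-(A)>0} f(A) \ = \ \frac{\#G_o}{\#G_m} \sum_{A \in \calP} f(A)\, \frac{V_o(A)}{N^-(A)} .
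\end{equation}
To see this, sum $f/N^-$ over the pairs $(A,g) \in \calP \times G$ with $go \in A$, grouping them first by $A$ and then by $g^{-1}A$. Since $V_o(A) \leq |A|+1$, equation \eqref{Eqn:Reroot} and Theorem~\ref{Thm:Gap} imply
\begin{equation}\label{Eqn:Compare}
t_n \ \leq \ \bar a_n \ \leq \ C t_n + O(\lambda_1^n).
\end{equation}

\begin{construction}[Germs]\label{Const:Germs}
Direct every cut of a planted animal away from $x_0$. Call the cut \emph{forward} if it is then a translate of the directed path $m$. A \emph{germ} is a planted animal $B$ in which every forward cut other than $m$ ends at a leaf. These cuts are the \emph{ports} of $B$. We order the ports, and for each one we fix an element of $G$ carrying $m$ to it. Set
\[
\xi(B) = \#\{\text{ports of } B\} \qquad \text{and} \qquad \zeta(B) = |B|-|m| .
\]
The path $m$ itself is a germ, with $\xi=\zeta=0$.

Given $A \in \calP$, take the forward cuts other than $m$ that are not separated from $m$ by another forward cut. Split $A$ along each of them, using Theorem~\ref{Thm:Amalgam}. The result is a germ, together with a translate of a planted animal at each port. By the same theorem, every germ and every choice of planted animals at its ports arise from exactly one $A$.

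Iterating, we obtain a bijection between $\calP$ and the finite ordered rooted trees in which each vertex $u$ is labeled by a germ $B_u$ and has $\xi(B_u)$ children. By Lemma~\ref{Lem:Weights}\eqref{Itm:Product},
\begin{equation}\label{Eqn:Factor}
|A|-|m| = \sum_u \zeta(B_u) \qquad \text{and} \qquad \frac{w(A)}{w(m)} = \prod_u \frac{w(B_u)}{w(m)} .
\end{equation}
\end{construction}

\begin{lemma}\label{Lem:Support}
Some germ has at least two ports. The vectors $(\xi(B),\zeta(B))$ include $0$ and generate $\ZZ^2$.
\end{lemma}

\begin{proof}
By Theorem~\ref{Thm:Gap}, some animal has $N^- \geq 1$ and $N^+ \geq 3$. A translate of it is planted and has two forward cuts ending at leaves. Its tree has two childless vertices, so one of its germs has at least two ports.

Add to $m$ the vertex $y_0'$ and the next one or two vertices of $\beta$, along with the edge $y_0y_0'$ and the edges of $\beta$ joining them. For site animals, pass to the induced subgraph. The new vertices lie in $\Omega(m,y_0)$, so we obtain germs with $(\xi,\zeta) = (0,2)$ and $(0,3)$.

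It remains to find a germ with exactly one port. Among planted animals with a forward cut other than $m$, let $B$ have the fewest vertices. By Theorem~\ref{Thm:Amalgam}, $B$ is a germ. If it had two ports, we could delete the leaf at the end of one of them. The other cuts would still be struts satisfying \eqref{Eqn:CutSystem}, contradicting minimality.
\end{proof}

Consider the generating function
\[
T(z) = \sum_{A \in \calP} \frac{w(A)}{w(m)}\, z^{|A|-|m|} .
\]
By \eqref{Eqn:Compare}, its radius of convergence is $z_c$. Construction~\ref{Const:Germs} gives
\begin{equation}\label{Eqn:Recursion}
T(z) = \sum_{\text{germs } B} \frac{w(B)}{w(m)}\, z^{\zeta(B)}\, T(z)^{\xi(B)} .
\end{equation}
Since $T \geq 1$ and some germ has $\xi \geq 2$, we have $T \geq cT^2$ on $[z_c/2,z_c)$. Hence $\tau = T(z_c)$ is finite, and \eqref{Eqn:Recursion} holds at $z_c$ by monotone convergence. Thus
\[
\PP(B) = \frac{w(B)}{w(m)}\, z_c^{\zeta(B)}\, \tau^{\xi(B)-1}
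\]
is a probability measure on germs. Let $\TT$ be the resulting labeled Galton--Watson tree, and $Z$ its total size. Every finite tree satisfies $\sum_u (\xi(B_u)-1) = -1$, so \eqref{Eqn:Factor} gives
\begin{equation}\label{Eqn:Boltzmann}
\PP(\TT \text{ is the tree of } A) = \frac{w(A)\, z_c^{|A|-|m|}}{w(m)\, \tau} \qquad \text{for } A \in \calP.
\end{equation}
These probabilities add up to $1$. Therefore $\TT$ is almost surely finite, and $\EE\xi \leq 1$.

\subsection{Criticality}

\begin{lemma}\label{Lem:FewPorts}
There is $\epsilon'>0$ such that $\zeta' = \zeta\, \one_{\{\xi \leq \epsilon'\zeta\}}$ has an exponential tail. We have $\zeta \leq \xi/\epsilon' + \zeta'$.
\end{lemma}

\begin{proof}
Every germ contains $x_0$ and satisfies $N^+(B) \leq \xi(B)+1$. For $\epsilon'<\epsilon$, Theorem~\ref{Thm:Gap} therefore gives $\PP(\zeta=n,\ \xi \leq \epsilon' n) \leq C(\lambda_1/\lambda)^n \tau^{\epsilon' n}$. Choose $\epsilon'$ so small that this decays exponentially.
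\end{proof}

\begin{proposition}\label{Prop:Critical}
We have $\EE\xi=1$, and both $\xi$ and $\zeta$ have finite variance.
\end{proposition}

\begin{proof}
Since $\EE\xi \leq 1$, Lemma~\ref{Lem:FewPorts} shows that $\EE\zeta<\infty$. Since $\tau<\infty$, inequality \eqref{Eqn:Compare} shows that $g(z_c)<\infty$, and that
\[
g(z_c)-g(z) \leq C\big(\tau-T(z)\big) + C(z_c-z) \qquad \text{for } 0 \leq z<z_c .
\]
For $\theta>0$, put $q = 1-\EE[e^{-\theta Z}] = 1-T(z_ce^{-\theta})/\tau$. Then $q \to 0$ as $\theta \to 0$, and Proposition~\ref{Prop:MeanField} gives $q \geq c\sqrt\theta$ for small $\theta$.

Conditioning on the root label, we get
\[
1-q = \EE\big[e^{-\theta\zeta}(1-q)^\xi\big] \geq \EE\big[(1-q)^\xi\big] - \theta\, \EE\zeta .
\]
This rearranges to
\[
\EE\big[(1-q)^\xi - 1 + \xi q\big] + (1-\EE\xi)\, q \ \leq \ \theta\, \EE\zeta \ \leq \ Cq^2 .
\]
Both terms on the left are non-negative. Divide by $q^2$ and let $\theta \to 0$. The second term forces $\EE\xi=1$. By Fatou's lemma, the first gives $\EE[\xi(\xi-1)] \leq 2C$. Finally, $\EE\zeta^2<\infty$ by Lemma~\ref{Lem:FewPorts}.
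\end{proof}

\subsection{Exact asymptotics}
The following result contains Theorems~\ref{Thm:Count} and~\ref{Thm:Percolation}. The assertions about $\lambda$ in the latter were noted after Theorem~\ref{Thm:PercFacts}.

\begin{theorem}\label{Thm:Main}
In each of the four models, and for every vertex $o$, there is $\alpha>0$ such that $a_n(o) \sim \alpha\, n^{-3/2}\lambda^n$.
\end{theorem}

\begin{proof}
By Lemma~\ref{Lem:Support} and Proposition~\ref{Prop:Critical}, we may apply Proposition~\ref{Prop:TotalSize}. Together with \eqref{Eqn:Boltzmann}, it yields a constant $\alpha_0>0$ such that
\begin{equation}\label{Eqn:Planted}
t_n = w(m)\, \tau\, \lambda^{n-|m|}\, \PP(Z = n-|m|) \sim \alpha_0\, n^{-3/2}\lambda^n .
\end{equation}
Let $\PP_n$ be the law of $\TT$ given $Z=n-|m|$. Under $\PP_n$, a planted animal $A$ of size $n$ has probability $w(A)/t_n$.

Both $V_o$ and $N^-$ are sums over germs. For the first,
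\[
V_o(A) = V_o(m) + \sum_u \big(V_o(B_u)-V_o(m)\big).
\]
For the second, suppose that no element of $G$ reverses $m$. Then the cuts other than $m$ counted by $N^-$ are the non-forward cuts ending at leaves, so $N^-(A) = 1+\sum_u (N^-(B_u)-1)$. If some element reverses $m$, then all cuts are forward, and $N^-(A) = 1+\#\{u : B_u=m\}$.

All of these summands are non-negative and at most $C(\zeta(B_u)+1)$. By Proposition~\ref{Prop:TotalSize}\eqref{Itm:LLN}, the ratios $V_o/n$ and $N^-/n$ converge in $\PP_n$--probability to constants $\nu_o$ and $\nu$. We have $\nu \geq \epsilon$, by Theorem~\ref{Thm:Gap} and \eqref{Eqn:Planted}. We also have $\nu_o>0$. Indeed, by Proposition~\ref{Prop:Tips}, every admissible animal has a translate inside a planted one, so some germ satisfies $V_o(B)>V_o(m)$.

Now Theorem~\ref{Thm:Gap} and \eqref{Eqn:Reroot} give
\begin{equation}\label{Eqn:Final}
a_n(o) = \frac{\#G_o}{\#G_m}\; t_n\; \EE_n\Big[ \frac{V_o}{N^-}\, \one_{\{N^->\epsilon n\}} \Big] + O(\lambda_1^n).
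\end{equation}
The random variable in brackets is bounded, and converges in probability to $\nu_o/\nu$. The theorem follows from \eqref{Eqn:Planted}.
\end{proof}

\section{Beyond counting}\label{Sec:Shape}

In this section, we show that distances in a large animal are nearly proportional to distances in its tree of germs. We write $o_P(\sqrt n)$ for an error that, divided by $\sqrt n$, tends to $0$ in $\PP_n$--probability, uniformly over the vertices involved.

By Proposition~\ref{Prop:TotalSize}\eqref{Itm:LLN}, the ratio $\#\TT/n$ converges to a positive constant, and the empirical offspring distribution of $\TT$ converges together with its second moment. The same statement, applied to $(\xi+\zeta)^2 \one_{\{\xi+\zeta>M\}}$ for large $M$, shows that
\begin{equation}\label{Eqn:SmallGerms}
\max_u \big(\xi(B_u)+\zeta(B_u)\big) = o_P(\sqrt n).
\end{equation}
The $\PP_n$--probability of an unlabeled ordered tree depends only on its empirical offspring distribution. After conditioning on this distribution, we may thus apply Theorem~\ref{Thm:BM} to $\TT$ and to its mirror image. In particular, the height of $\TT$ divided by $\sqrt n$ is tight.

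A \emph{step} is a pair $(B,i)$, consisting of a germ and one of its ports. Since $\EE\xi=1$, the formula $\hat\PP(B,i) = \PP(B)$ defines a probability measure on steps. The path from the root to $u \in \TT$ is a sequence of $|u|$ steps. For a function $f$ on steps, let $S_f(u)$ be the sum of $f$ along this sequence. Call $f$ \emph{regular} if $\hat\EE|f|<\infty$ and
\[
S_f(u) = |u|\, \hat\EE f + o_P(\sqrt n).
\]
Regular functions form a vector space.

\begin{lemma}\label{Lem:Regular}
If $0 \leq f(B,i) \leq \zeta(B)$ for all steps, then $f$ is regular.
\end{lemma}

\begin{proof}
First, every function $f_0$ with an exponential moment under $\hat\PP$ is regular. Indeed, in the unconditioned tree, the expected number of vertices of height $k$ whose sequence of steps lies in a given set equals the $\hat\PP^{\otimes k}$--measure of that set. Fix $\eta>0$. By Chernoff's bound, the probability that some $u$ satisfies $\big|S_{f_0}(u)-|u|\hat\EE f_0\big| > \eta(|u|+\sqrt n)$ is at most
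\[
\sum_{k \geq 0} 2e^{-c(k+\sqrt n)} = o(n^{-3/2}).
\]
So this event is also negligible under $\PP_n$. In particular, bounded functions are regular, and so is the function $\zeta'$ of Lemma~\ref{Lem:FewPorts}.

Next, $S_{\xi-1}(u)$ is the sum of $W(u)$ and the corresponding quantity in the mirror image of $\TT$. By Theorem~\ref{Thm:BM}, it equals $\sigma^2|u| + o_P(\sqrt n)$. Since $\hat\EE[\xi-1] = \EE[\xi(\xi-1)] = \sigma^2$, the function $\xi$ is regular.

Hence $F = \xi/\epsilon'+\zeta'$ is regular, and $0 \leq f \leq F$. For every $M$,
\[
f\, \one_{\{F \leq M\}} \ \leq \ f \ \leq \ f\, \one_{\{F \leq M\}} + \big(F - F\, \one_{\{F \leq M\}}\big).
\]
Both bounds are regular, and their means tend to $\hat\EE f$ as $M \to \infty$. It follows that $f$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Shape}]
Both conclusions depend only on the $G$--orbit of $A_n$. By \eqref{Eqn:Reroot}, the law of this orbit, away from an exponentially unlikely event, is obtained from its law under $\PP_n$ by weighting with the random variable in \eqref{Eqn:Final}. That variable is bounded and converges to a positive constant, so the total variation distance between the two laws tends to $0$. We may therefore work with a planted animal $A$ of law $\PP_n$.

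Let $f(B,i)$ be the distance in $B$ from $y_0$ to the end of the $i$-th port. Then $1 \leq f \leq \zeta$, so $f$ is regular, and $\rho = \hat\EE f$ is positive. For $u \in \TT$, let $y_u$ be the copy of $y_0$ in the translate of $B_u$ lying in $A$. The distance in $A$ from $y_0$ to $y_u$ is $S_f(u)$.

Let $u \wedge v$ be the last common ancestor of $u$ and $v$. Cuts separate $A$, and all germs are small by \eqref{Eqn:SmallGerms}. Therefore,
\begin{align*}
\dist_A(y_u,y_v) &= S_f(u)+S_f(v)-2S_f(u \wedge v) + o_P(\sqrt n) \\
&= \rho \dist_\TT(u,v) + o_P(\sqrt n).
\end{align*}
Also by \eqref{Eqn:SmallGerms}, every vertex of $A$ lies within $o_P(\sqrt n)$ of some $y_u$. Thus the first conclusion follows from Theorem~\ref{Thm:BM}.

For the second conclusion, note that $y_u$ and $y_v$ lie in pieces separated by at least $\dist_\TT(u,v)$ cuts. Lemma~\ref{Lem:PingPong} gives $\dist(y_u,y_v) \geq 2\dist_\TT(u,v)$, so we may take $c' = 2/\rho$.
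\end{proof}

\section{Examples and open problems}\label{Sec:Examples}

\subsection{The role of the hypotheses}

\begin{example}\label{Ex:Line}
Let $\Upsilon$ be the standard Cayley graph of $\ZZ$. Site animals are intervals, so $a_n=n$. Thus Theorem~\ref{Thm:Count} fails for elementary hyperbolic groups.
\end{example}

\begin{example}\label{Ex:Product}
Let $G = F_2 \times \ZZ$, with its standard generators, and measure Gromov products in the Cayley tree of $F_2$. This action is non-elementary but not acylindrical. Let $A$ be the union of a ball of radius $r$ in $F_2 \times \{0\}$ and a segment of length $n$ in $\{1\} \times \ZZ$, both containing the identity.

If $A' \supset A$, the leaf of a tip of $A'$ cannot project to the interior of this ball. So when $r$ is large compared to $R$, no tip can be attached near the segment. Since $n$ is arbitrary, Proposition~\ref{Prop:Tips} fails for this action. We nonetheless expect \eqref{Eqn:Law} to hold for this group.
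\end{example}

\subsection{Open questions}

\begin{prob}\label{Prob:Nonamenable}
Prove \eqref{Eqn:Law} for every nonamenable Cayley graph. Natural first cases are $F_2 \times \ZZ$ and $\mathrm{SL}_3(\ZZ)$.
\end{prob}

\begin{prob}
Does the size of a random germ have an exponential tail? We prove only that it has finite variance. An exponential tail would make equation \eqref{Eqn:Recursion} analytic near $(z_c,\tau)$, and would open the way to a full asymptotic expansion of $a_n$.
\end{prob}

\begin{prob}
Determine the values $p>p_c$ for which finite clusters obey Theorem~\ref{Thm:Percolation}. Sections~\ref{Sec:PingPong} and~\ref{Sec:Gap} apply to every $p \in (0,1)$, so the question is whether Proposition~\ref{Prop:MeanField} remains true.
\end{prob}

\end{document}
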